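\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\ku}{\Bbbk}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Sb}{\mathbb S}
\newcommand{\Vb}{\mathbb V}
\newcommand{\Rs}{\mathsf R}
\newcommand{\Ss}{\mathsf S}
\newcommand{\Ts}{\mathsf T}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\PaB}{\mathrm{PaB}}
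\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{introteo}{Theorem}
\renewcommand{\theintroteo}{\Alph{introteo}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{claim}{Claim}[section]
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\title[Cohomology of finite tensor categories]{Finite generation of cohomology for finite tensor categories in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the finite generation conjecture of Etingof and Ostrik in characteristic zero: the cohomology ring of every finite tensor category, and in particular of every finite-dimensional Hopf algebra, is finitely generated, and the cohomology of every object is a finite module over it. For braided categories we also prove that the cohomology ring vanishes in odd degrees. It follows that the Hopf algebras of a given dimension have only finitely many Drinfeld doubles up to twist. The proof uses Frobenius weights on braid groups to degenerate the principal block of a modular tensor category to a Koszul algebra.
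\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Background}

The purpose of this paper is to prove the finite generation conjecture for finite tensor categories in characteristic zero. For such a category $\Bc$ and an object $M$ put
$$H^\bullet(\Bc,M)=\Ext^\bullet_\Bc(\uno,M),\qquad H^\bullet(\Bc)=H^\bullet(\Bc,\uno).$$
Etingof and Ostrik \cite{EO} conjectured that the algebra $H^\bullet(\Bc)$ is finitely generated and that each $H^\bullet(\Bc,M)$ is a finitely generated module over it. For Hopf algebras the question was raised earlier by Friedlander and Suslin \cite{FS}.

The conjecture has been established for several families. These include finite group schemes \cite{FS} and supergroup schemes \cite{Dru}, small quantum groups \cite{GK}, large classes of pointed Hopf algebras over abelian groups \cite{MPSW,AAPW}, and categories of finite representation type \cite{Be}. Negron and Plavnik \cite{NP} studied its behaviour under duality and Drinfeld centers. These results use specific structure of the categories involved, and the general case is recorded as open in \cite{Be}.

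A second motivation comes from the work of Lentner and Mombelli \cite{LM}. They reconstruct a braided Hopf algebra from a tensor functor with a section, and they have two applications in view: the non-semisimple modular categories of logarithmic conformal field theory, and the problem of deciding when a lifting of a Hopf algebra is a cocycle twist. For the latter they ask for a general argument. Infinitesimally, this is a problem about the cohomology of a braided category. A first order deformation of a Hopf algebra $H$ comes from twists of its product and coproduct exactly when its class in $H^3(D(H),\ku)$ is zero, where $D(H)$ is the Drinfeld double.

\subsection*{Our approach}

Let $\ku$ be an algebraically closed field of characteristic zero. We prove the following results.

\begin{introteo}\label{A}
Let $\Bc$ be a finite tensor category over $\ku$. Then $H^\bullet(\Bc)$ is a finitely generated algebra, and $H^\bullet(\Bc,M)$ is a finitely generated $H^\bullet(\Bc)$-module for every $M\in\Bc$.
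\end{introteo}

\begin{introteo}\label{B}
If $\Bc$ is braided, then $H^i(\Bc)=0$ for all odd $i$.
\end{introteo}

\begin{introteo}\label{C}
For every $n$, the Drinfeld doubles of the $n$-dimensional Hopf algebras over $\ku$ form finitely many classes under twist equivalence of quasitriangular Hopf algebras.
\end{introteo}

Kaplansky conjectured that there are finitely many Hopf algebras in each dimension. This is false, even up to cocycle twist \cite{EG}. Theorem \ref{C} says that it becomes true on passing to Drinfeld centers.

It suffices to prove Theorems \ref{A} and \ref{B} for a modular category $\Cc$. The braid group representations of $\Cc$ are local systems on configuration spaces. After a specialization, their constituents come from $\ell$-adic sheaves over a finite field. Frobenius weights then give a one-parameter family $\Cc_t$ of braided structures on the same abelian category. We show that a tensor subcategory containing the principal block has a limit $\Cc_0$ at $t=0$, which is again a finite tensor category and in which the relevant local systems are pure. Next we embed the $\Ext$ groups of $\Cc_0$ in the cohomology of explicit constructible sheaves. Deligne's bounds force the principal block of $\Cc_0$ to be Koszul. Its Koszul dual satisfies a polynomial identity, and a localization argument shows that it is finite over $H^\bullet(\Cc_0)$. This gives both theorems for $\Cc_0$. Because the odd cohomology vanishes, they lift back to $\Cc$.

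The proof depends on deep theorems of Deligne, Lafforgue and Gaitsgory, stated in Section \ref{sec:prelim}. Several of its ideas have earlier sources. The specialization argument is Drinfeld's \cite{Dr2}, see also \cite{dJE}, and weight gradings on fundamental groups were studied by Pridham \cite{Pr}. Godfard \cite{Go} used a Hodge-theoretic family like $\Cc_t$ to prove that braided \emph{fusion} categories have semisimple braid group representations. In his setting the local monodromies are finite; here their unipotent parts make the existence of the limit a problem. That purity leads to Koszulity is a principle of \cite{BGS}.

\medbreak

The paper is organized as follows. Section \ref{sec:prelim} reduces the theorems to modular categories. Section \ref{sec:twist} expresses the duality maps of a simple projective object through the twist, which is what makes the limit exist. Sections \ref{sec:arith} and \ref{sec:weights} introduce weights. We construct $\Cc_0$ in Section \ref{sec:limit}, prove Koszulity in Section \ref{sec:koszul}, and prove Theorems \ref{A} and \ref{B} in Section \ref{sec:fg}. Theorem \ref{C} is proved in Section \ref{sec:appl}.

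\section{Preliminaries}\label{sec:prelim}

We follow \cite{EGNO} for finite tensor categories. Their projective objects are injective and form a tensor ideal. We write $M^n$ for a tensor power. The \emph{principal block} is the block of $\uno$. An object of a braided category is \emph{transparent} if its double braiding with every object is trivial. A \emph{modular category} is a finite ribbon category, not necessarily semisimple, whose transparent objects are sums of copies of $\uno$. We shall use that, in an abelian monoidal category with exact tensor product, the cokernel of a morphism between dualizable objects is dualizable.

\subsection{Two reductions}

\begin{defi}
A finite tensor category has \emph{property} (F) if it satisfies the conclusion of Theorem \ref{A} and its cohomology ring vanishes in odd degrees.
\end{defi}

This property depends only on the principal block and the object $\uno$, and it is insensitive to extension of the ground field.

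\begin{lema}\label{generize}
Let $\Oc$ be a discrete valuation ring, $E$ an $\Oc$-algebra and $\uno$ an $E$-module, both free of finite rank over $\Oc$. Assume that the module categories of both geometric fibres underlie finite tensor categories with unit $\uno$. If the special fibre has \textup{(F)}, then so does the generic fibre.
\end{lema}

\begin{proof}
Let $t$ be a uniformizer, let $M$ be an $E$-module which is free of finite rank over $\Oc$, and put $H^i(M)=\Ext^i_E(\uno,M)$. These are finite $\Oc$-modules, and there are exact sequences
$$0\to H^i(M)/t\to \Ext^i_{E/t}(\uno/t,M/t)\to H^{i+1}(M).$$
By Nakayama's lemma $H^i(\uno)=0$ for odd $i$. Hence $H^\bullet(\uno)/t$ is the cohomology ring of the special fibre. This ring is noetherian, so $H^\bullet(M)/t$ is finitely generated over it. Algebra and module generators lift by Nakayama's lemma, and every module of the generic fibre comes from some $M$.
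\end{proof}

\begin{lema}\label{reduce}
If all modular categories have \textup{(F)}, then Theorems \ref{A} and \ref{B} hold.
\end{lema}

\begin{proof}
The forgetful functor $\Zc(\Bc)\to\Bc$ has an exact right adjoint $I$, and $H^\bullet(\Bc,M)=H^\bullet(\Zc(\Bc),IM)$. So finite generation descends from $\Zc(\Bc)$ to $\Bc$, as observed in \cite{NP}. If $\Bc$ is braided, the forgetful functor has a monoidal section. Then $H^\bullet(\Bc)$ is a retract of $H^\bullet(\Zc(\Bc))$, and (F) descends. It remains to prove (F) for the unimodular braided category $\Cc=\Zc(\Bc)$.

Let $\upsilon$ be the canonical automorphism of $\id_\Cc$ of which any ribbon twist is a square root. The pairs $(M,\vartheta)$ with $\vartheta\in\Aut(M)$ and $\vartheta^2=\upsilon_M$ form a ribbon category $\widetilde\Cc$, cf.\ \cite{KT}. Since $\upsilon$ has a square root in $\End(\id_\Cc)$, the abelian category $\widetilde\Cc$ is $\Cc\oplus\Cc$. So it is unimodular and has the same principal block as $\Cc$. By \cite[Prop.~3.13]{LW} it is spherical, and by \cite[Thm.~5.11]{Sh2} its center is modular. Thus $\widetilde\Cc$ has (F), and so does $\Cc$.
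\end{proof}

\subsection{Results on $\ell$-adic sheaves}

Weights are taken with respect to a fixed isomorphism $\Ql\cong\mathbb C$. Varieties in this subsection are over a finite field of characteristic different from $\ell$, and cohomology is geometric.

\begin{itemize}
\item[(S1)] \cite{La,De2} An irreducible lisse Weil sheaf on a smooth variety is a twist of one that is pure of weight $0$.
\item[(S2)] \cite[1.8.4--1.8.9, 3.3]{De1} Let $V$ be lisse and pure of weight $w\in\mathbb Z$ on a smooth variety. Then $H^1(V)$ has integral weights $\ge w+1$, and $\jmath_*V$ has weights $\le w$ for every open immersion $\jmath$. Along a smooth boundary divisor where $V$ is tame, the $i$-th graded piece of the monodromy filtration is pure of weight $w+i$. If a constructible sheaf $\Fc$ has weights $\le w$, then $H^i_c(\Fc)$ has weights $\le w+i$.
\item[(S3)] \cite{dJ,Ga} Let $\mathbb F$ be a finite field of odd characteristic $\ell$. A continuous representation over $\mathbb F((s))$ of the fundamental group of a smooth variety has finite image on the geometric fundamental group.
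\end{itemize}

\section{The unipotent part of the twist}\label{sec:twist}

Let $\Cc$ be a modular category. Write the Jordan decomposition of its twist as $\theta=\theta_s\exp N$, and define $d\ge0$ by
$$N^d\neq0,\qquad N^{d+1}=0.$$

\subsection{Traces}

Let $\Tc$ be the space of traces on the projective objects, that is, of families of linear forms $a_P:\End(P)\to\ku$ with $a(fg)=a(gf)$. An endomorphism $f$ of a projective object has a class $[f]\in\Tc^*$. The algebra $\End(\id_\Cc)$ acts on $\Tc$ and $\Tc^*$ by \emph{multiplication}. Every object $M$ has a character $\chi_M\in\Tc$, given by the trace on $\Hom(P,M)$, and the characters of the simple objects are linearly independent.

An exact functor $F$ pushes traces forward by $(F_*a)(f)=a(F^{\mathrm{la}}f)$, where $F^{\mathrm{la}}$ is the left adjoint. For $F=\ot$ this defines the \emph{convolution} $*$ on $\Tc$. It is commutative, has unit $\chi_\uno$, and depends only on the functor $\ot$. The isomorphisms $\Hom(M,M')\cong\Hom(\uno,M'\ot M^*)$ identify $(\Tc,*)$ with the usual algebra of class functions $\Hom(\uno,\int^M M\ot M^*)$, cf.\ \cite{Sh1}.

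We recall the following facts from \cite{Ly,GR}. There is a \emph{modified trace} $\mu\in\Tc$, unique up to a scalar. It is invariant under partial traces, and the pairings $\mu(fg)$ are perfect. Encircling a strand defines an algebra isomorphism $\delta:(\Tc,*)\to\End(\id_\Cc)$. The operator $\Ss a=\delta(a)\mu$ and the multiplication $\Ts$ by $\theta$ give a projective action of $SL_2(\mathbb Z)$. With a suitable orientation convention and $\Ts'=\Ss^{-1}\Ts\Ss$, we have
\begin{equation}\label{modular}
\Ss^{-1}=\kappa\,\Ts\Ts'\Ts\quad(\kappa\in\ku^\times),\qquad \Ss^2\Ts=\Ts\Ss^2,\qquad \Ss^2\chi_\uno\in\ku\chi_\uno .
\end{equation}

The characters of the algebra $(\Tc,*)$ are the maps $\gamma_L(a)=\delta(a)_L$, with $L$ simple. The Frobenius--Perron dimension is a character of the subalgebra spanned by the $\chi_M$, so it extends to $\Tc$. We can therefore fix a simple object $X$ with
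\begin{equation}\label{X}
\gamma_X(\chi_M)=\FPdim M\qquad\text{for all }M.
\end{equation}
For a nonzero projective $P$, the nonzero endomorphism $\delta(\chi_P)_X$ factors through a projective object. Hence $X$ is projective, as in \cite{GR}. We normalize $\mu(\id_X)=1$, and we let $e\in\Tc^*$ be the class of the endomorphism $\coev\circ\ev$ of $X\ot X^*$. Every trace has the form $z\mu$ with $z\in\End(\id_\Cc)$. Therefore
\begin{equation}\label{e}
e=\gamma_\uno\circ\Ss^{-1},\qquad [\id_X]=\gamma_X\circ\Ss^{-1},\qquad [uv]=\mu(uv)\,e
\end{equation}
for all $u:\uno\to P$ and $v:P\to\uno$ with $P$ projective.

\subsection{An action of $\mathfrak{sl}_2$}

Put $N'=\Ss^{-1}N\Ss=\Ss N\Ss^{-1}$. This is convolution with a nilpotent element. The next proof begins with a variant of the determinant argument for Vafa's theorem \cite{Et}.

\begin{lema}\label{sl2}
The operator $N$ is a differential operator of order at most two on $(\Tc,*)$. The operators $N$, $\mathsf h=[N',N]$, $-N'$ form an $\mathfrak{sl}_2$-triple, which commutes with the semisimple parts $\Ts_s$ and $\Ts'_s$.
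\end{lema}

\begin{proof}
Let $\tau$ be a trace on a finite-dimensional algebra. Then $g\mapsto\tau(\log g_u)$, where $g_u$ is the unipotent part, is a homomorphism on the group of units. Indeed, write $g=g_0(1+x)$ with $g_0$ in a Wedderburn subalgebra and $x$ in the radical. By the Campbell--Hausdorff formula, $g\mapsto\tau(\log(1+x))$ is a homomorphism of algebraic groups. It kills semisimple elements, and its differential agrees with $\tau$ on nilpotent elements.

Let $F$ be the triple tensor product functor, $a,b,c\in\Tc$, and $f\in\End(P)$. The algebra $\End(F)$ acts on $F^{\mathrm{la}}P$, commuting with $F^{\mathrm{la}}f$. So it has the trace $\tau(g)=(a\ot b\ot c)(g\circ F^{\mathrm{la}}f)$. The lantern relation $\theta_{123}\theta_1\theta_2\theta_3=\theta_{12}\theta_{13}\theta_{23}$ in $\End(F)$ now gives
$$N(abc)+N(a)bc+N(b)ac+N(c)ab=N(ab)c+N(ac)b+N(bc)a,$$
where products are convolutions. This is the first assertion.

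Differential operators commute with idempotents, so $[N,\Ts'_s]=0$. Also $\ad_{N'}^3N=0$. Conjugation by $\Ss$ gives $[N',\Ts_s]=0$ and $\ad_N^3N'=0$. Hence
\begin{equation}\label{rhow}
\Ss^{-1}=\kappa\,\rho\, w,\qquad \rho=\Ts_s\Ts'_s\Ts_s,\qquad w=\exp(N)\exp(N')\exp(N),
\end{equation}
and $\rho$ commutes with $N$ and $N'$. It follows that $wNw^{-1}=N'$, that is, $\exp(\ad_{N'})N=\exp(-\ad_N)N'$. Expanding both sides, we obtain
$$z:=N-\tfrac12\ad_N^2N'=N'-\tfrac12\ad_{N'}^2N .$$
So $z$ commutes with $N$ and $N'$, and $N-z$, $\mathsf h$, $z-N'$ is an $\mathfrak{sl}_2$-triple. In particular $z$ is nilpotent. By the second formula $z$ has order zero, so it is a convolution operator. Since $\Ss z\Ss^{-1}=z$, it is also multiplication by a nilpotent element of $\End(\id_\Cc)$, and such an element kills $\chi_\uno$. A convolution operator that kills the unit is zero.
\end{proof}

\begin{prop}\label{socle}
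We have $e=N^d\psi$, where $\psi$ belongs to a finite subset of $\Tc^*$ that depends only on the abelian category $\Cc$, the functor $\ot$, the object $X$ and $\theta_s$. This subset does not change under extension of $\ku$.
\end{prop}

\begin{proof}
The operator $\mathsf h$ has order at most one, and derivations of $(\Tc,*)$ take values in the radical. So $\gamma_\uno\circ\mathsf h=j\gamma_\uno$ for some integer $j$. We claim that $j=d$.

Let $f\in\Tc$ be the primitive idempotent with $\gamma_\uno(f)=1$. The local algebra $f*\Tc$ is an $\mathfrak{sl}_2$-submodule, and $Nf=f*N\chi_\uno=0$. The component $f_j$ of $f$ of weight $j$ is thus a highest weight vector. It is invertible in $f*\Tc$, because $\gamma_\uno(f_j)=1$. From $N'^{\,j+1}f_j=0$ we get $N'^{\,j+1}=0$ on $f*\Tc$, and hence $N^{j+1}=0$ on $f*\Tc$. By \eqref{modular}, $\Ss\mu$ is a multiple of $\chi_\uno$, so $a*\mu=\gamma_\uno(a)\mu$ for all $a$. Therefore $\mu\in f*\Tc$ and $N^{j+1}\mu=0$, which gives $d\le j$. On the other hand $N^j\ne0$, since $j$ is a highest weight. This proves the claim.

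Since $\gamma_\uno\circ N'=0$, the claim gives $\gamma_\uno\circ w=\pm\gamma_\uno\circ N^d/d!$. By \eqref{e} and \eqref{rhow},
$$e=N^d\psi,\qquad \psi=\pm\frac{\kappa}{d!}\,\gamma_\uno\circ\rho .$$
The nilpotent operators $N$ and $N'$ commute with the block idempotents, and the block of $X$ contributes a line to $\Tc$. So they kill $[\id_X]$, and \eqref{e} gives $[\id_X]=\kappa\,\gamma_X\circ\rho$. Thus $\psi$ is determined up to sign by $d$, $\gamma_\uno$, $\gamma_X$ and $\Ts_s'$. There are finitely many possibilities for each of these: $d<\dim\Tc$, the algebra $\Tc$ has finitely many characters, and $\Ts'_s$ is a semisimple convolution operator with the same eigenvalues as $\theta_s$.
\end{proof}

\section{Arithmetic modular categories}\label{sec:arith}

\subsection{Parenthesized braids}

We recall some standard material \cite{Dr1,IM,DPP}. Let $C_n$ be the space of $n$ distinct ordered points of $\mathbb A^1$ modulo translation, so that $C_n\cong\Gm\times M_{0,n+1}$ for $n\ge2$. Parenthesized permutations define tangential base points of $C_n$ over $\mathbb Z$. The fundamental groupoids $\PaB(n)$ of $C_n(\mathbb C)$ at these points form an operad, whose algebras are the braided monoidal categories. Inserting the unit object corresponds to forgetting a point. The composition
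$$\PaB(m)\times\PaB(r)\to\PaB(m+r-1)$$
comes from the punctured normal bundle of the boundary divisor along which $r$ points collide. We call its two factors \emph{outer} and \emph{inner}. The group $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on the profinite completion of this operad.

For a prime $p$, let $\Sb$ be the spectrum of a strict henselization of $\mathbb Z_{(p)}$ inside $\mathbb C$. Let $\Gamma(n)$ be the fundamental groupoid of $C_n$ over $\Sb$. It is the tame fundamental groupoid of the special fibre, and a quotient of the completion of $\PaB(n)$. The $\Gamma(n)$ form an operad on which a Frobenius element $\phi$ at $p$ acts. We freely replace $\phi$ by a power.

\begin{defi}
A continuous representation of $\Gamma(n)$ over $\Ql$ is \emph{arithmetic} if each of its irreducible constituents is fixed by a power of $\phi$. A modular category over $\Ql$, with projective generator $P$, is \emph{arithmetic} if there is a prime $p\neq\ell$ such that, for all $n$, the action of $\PaB(n)$ on $V_n=\Hom(P,P^n)$ comes from an arithmetic representation of $\Gamma(n)$.
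\end{defi}

\subsection{Specialization}

Let $\Cc$ be a modular category, realized as the modules over an algebra $E$, and take $P=E$. Choose a finitely generated subring $\Rs_1\subset\ku$ over which the following are defined: $E$, the bimodule giving $\ot$, the unit object with its constraints, and the duality maps of $P$. We may assume that $E$ and $\uno$ are free over $\Rs_1$ and that the bimodule is projective over $E\ot E$.

The triples consisting of an associator, a braiding and a twist for these data form an affine $\Rs_1$-scheme $\Xc$ of finite type. Here the twist is required to be self-adjoint for the given evaluation of $P$. Among the points of characteristic zero, consider those where the two zigzag composites of $P$ are invertible and the largest transparent subobject of $P$ has the same dimension as in $\Cc$. They form an open set which contains $\Cc$, and they define modular categories.

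For a finite ring $B$, the groups $\Aut(\ot^n)$ attached to a point of $\Xc(B)$ are finite. So the action of $\PaB$ extends to the profinite completion. In this way the Galois group acts on $\Xc(B)$, naturally in $B$; it acts on twists through the cyclotomic character.

\begin{lema}\label{good}
Consider a point of $\Xc(B)$, with $B$ finite, such that $p$ does not divide the order of $\Aut(\ot^n)$ for $n\le4$. Then for all $n$ the action of $\PaB(n)$ factors through $\Gamma(n)$.
\end{lema}

\begin{proof}
For $n\le4$ this is Grothendieck's specialization theorem. Let $n\ge5$, and argue by induction. The monodromy along $\Gm$ and the local monodromies at the boundary of $\overline M_{0,n+1}$ are products of commuting twists. So their orders divide an integer $k$ prime to $p$. Let $\mathcal Y$ be the stack of $k$-th roots of the boundary components of $\overline M_{0,n+1}$. It is smooth and proper over $\Sb$, of relative dimension at least three. We have a finite \'etale cover of its geometric generic fibre, and we must extend it to $\mathcal Y$.

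On each geometric fibre of $\mathcal Y$, restriction of finite \'etale covers to the boundary $\partial\mathcal Y$ is an equivalence. Indeed, the boundary supports an ample divisor. The fibre has a finite flat cover by a smooth projective variety \cite{KV}, whose fibre powers are projective local complete intersections of dimension at least three. The assertion follows from the Lefschetz theorem \cite[XII, 3.5]{SGA2} and descent.

On each component of the boundary our cover is given by an outer and an inner braid group on fewer strands, so it extends over $\Sb$ by induction. The gluing isomorphisms extend uniquely, because intersections of components are smooth and proper. We obtain a cover of $\partial\mathcal Y$. Its special fibre extends to the special fibre of $\mathcal Y$, and then lifts to $\mathcal Y$. On the geometric generic fibre this lift agrees with the given cover along the boundary, and hence everywhere.
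\end{proof}

\begin{prop}\label{arith}
If all arithmetic modular categories have \textup{(F)}, then all modular categories have \textup{(F)}.
\end{prop}

\begin{proof}
Choose an irreducible component of $\Xc$ through $\Cc$. Let $\Spec\Rs$ be a nonempty affine open subscheme of $\Xc_{\mathrm{red}}$ inside this component, whose points of characteristic zero are modular. Up to extension of scalars, its generic point has the same abelian category and unit as $\Cc$. By Lemma \ref{generize} it suffices to find one arithmetic point of $\Spec\Rs$.

Consider the coefficients of the characteristic polynomials of all pure braids on all $V_n$. Finitely many of them generate the same field as all of them. Let $\Rs_0$ be the ring generated by these. After localizing both rings, $\Rs_0$ is smooth over $\mathbb Z$, and $\Rs$ is smooth and faithfully flat over $\Rs_0$. Then $\Rs_0=\Rs\cap\mathrm{Frac}\,\Rs_0$ contains all the coefficients. Choose a closed point $x$ of $\Spec\Rs$ whose residue field $\mathbb F$ has odd characteristic $\ell$. In the completion $\widehat\Rs$ at $x$, the closed $W(\mathbb F)$-subalgebra generated by the coefficients has the form
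$$\widehat\Rs_0=W(\mathbb F)[[x_1,\dots,x_r]],$$
and $\widehat\Rs$ is a power series ring over it.

Choose $p\ne\ell$ as in Lemma \ref{good} for the point $x$. The hypothesis of that lemma then holds for all finite quotients of $\widehat\Rs$, because the kernels of reduction are $\ell$-groups. So the $V_n$ become continuous representations of $\Gamma(n)$ over $\widehat\Rs$. We may assume that $\phi$ fixes $x$. Then it acts on the complete local ring of $\Xc$ at $x$, and hence on its reduced quotient $\widehat\Rs$. It sends the characteristic polynomial of $\gamma\in\Gamma(n)$ to that of $\phi(\gamma)$, so it preserves $\widehat\Rs_0$.

Put $B=\widehat\Rs_0/(\phi x_1-x_1,\dots,\phi x_r-x_r)$. Then $\dim B\ge1$. Suppose that $\dim B/\ell\ge1$. Then there is a continuous homomorphism $B\to\mathbb F'[[s]]$ with infinite image, for some finite field $\mathbb F'$. Extending it to $\widehat\Rs$, we get representations of the $\Gamma(n)$ over $\mathbb F'((s))$ with $\phi$-invariant characteristic polynomials. By the Brauer--Nesbitt theorem, their absolutely irreducible constituents are fixed by powers of $\phi$. After finite extensions of the fields and a rescaling of the intertwiner, each constituent extends continuously to the arithmetic fundamental group, as in \cite{Dr2}. By (S3) it has finite geometric image. So all coefficients lie in $\mathbb F'$, a contradiction.

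Hence $B$ is finite over $W(\mathbb F)$ and has a point in a finite extension of $\mathbb Z_\ell$. Extend this point to $\widehat\Rs$. At the resulting point of $\Spec\Rs$ the characters of all $V_n$ are $\phi$-invariant, so the point is arithmetic.
\end{proof}

\section{Weights on braid groups}\label{sec:weights}

From now until the end of Section \ref{sec:fg} we take $\ku=\Ql$. Let $\Pi(n)$ be the pro-algebraic groupoid whose representations are the arithmetic representations of $\Gamma(n)$. The image of $\PaB(n)$ is Zariski dense in it. For a base point $b$, write $\Pi_b$ for its automorphism group and $U_b$ for the unipotent radical of $\Pi_b$.

We say that Frobenius weight $-i$ has \emph{degree} $i$. By (S1), an irreducible arithmetic representation $V$ underlies a sheaf which is pure of weight $0$. By (S2), the degrees on its fibre $V_b$ are integers. These gradings are compatible with tensor products, so they define a cocharacter $\bar h_b$ of $\Pi_b/U_b$.

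\begin{lema}\label{sigma}
Frobenius acts locally finitely, with integral weights, on the coordinate rings of $\Pi(n)$. Let $\sigma$ be the action of $\Gm$ on $\Pi(n)$ given by the degree. Then $\bar h_b$ lifts to a $\sigma$-invariant cocharacter $h_b$ of $\Pi_b$, unique up to conjugation by $U_b^\sigma$. For every $\gamma:b\to b'$ in $\Pi(n)$ the path
$$\tau_t(\gamma)=h_{b'}(t)^{-1}\sigma_t(\gamma)h_b(t)$$
has a limit at $t=0$, and this limit is $1$ if $\gamma\in U_b$.
\end{lema}

\begin{proof}
Fix a finite $\phi$-stable set of irreducible representations and a bound on the Loewy length. The matrix coefficients of the representations with these constituents and this bound form a $\phi$-stable space. The layers of its socle filtration embed in finite sums of spaces
$$V_{b'}^*\ot H^1(V^{(1)})\ot\dots\ot H^1(V^{(k)})\ot V'_b,$$
where all the sheaves are pure of weight $0$. This proves the first assertion.

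Since $\Gm$ is linearly reductive, $\Pi_b^\sigma\to(\Pi_b/U_b)^\sigma$ is surjective, with pro-unipotent kernel. This gives the existence and uniqueness of $h_b$. By construction, $\tau$ is an action of $\Gm$ which is trivial on the reductive quotient of $\Pi(n)$. Hence every path is the product of a $\tau$-invariant path and an element of $U_b$. The abelianization of $U_b$ is $\prod_VH^1(V)^*\ot V_b$, over the irreducible $V$, and $\tau$ acts on it through the degree on $H^1(V)^*$. This degree is positive by (S2). So $\tau$ contracts $U_b$.
\end{proof}

By local finiteness, every arithmetic representation is a subquotient of a lisse Weil sheaf. So its restrictions along the compositions are arithmetic, and the $\Pi(n)$ form an operad. The action $\sigma$ respects the operad structure, because $\phi$ does. It multiplies the logarithm of the unipotent part of a full twist by $t^2$.

A \emph{graded representation} is a representation of $\Pi(n)\rtimes_\sigma\Gm$. Its \emph{level} is the difference of the given grading and the grading by $h_b$. By Lemma \ref{sigma}, paths do not lower the level. A graded representation with only one level is called \emph{pure}; by the same lemma it is semisimple. Conversely, a semisimple representation is pure of level $0$ when it is graded by $h$. For a mixed sheaf, level $i$ means weight $-i$. The same notions apply to products of the groupoids $\Pi(n)$.

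Put $\Oc=\ku[[t]]$ and $K=\ku((t))$. For any representation $V$ define lattices
$$\Lambda(V)_b=h_b(t)\,V_b[[t]]\subset V_b((t)).$$
By Lemma \ref{sigma} they do not depend on the choice of $h_b$, and the operators $\sigma_t(\gamma)$ preserve them. They are functorial and compatible with tensor products, duals and forgetting a strand. They are stable under rescaling of $t$. This makes $\Lambda(V)/t$, with $\gamma$ acting by $\sigma_t(\gamma)$, a pure representation of level $0$.

\begin{lema}\label{res}
Let $\Res V$ be the restriction of a representation $V$ to a product of an outer and an inner groupoid. Let $N$ be the logarithm of the unipotent part of the inner full twist, and assume that $N^{d+1}V=0$.
\begin{itemize}
\item[(i)] If $V$ is pure of level $0$, then the levels of $\Res V$ lie in $[-d,d]$, and the part of level $d$ is $N^dV$. In particular $N^dV$ is semisimple for the outer groupoid.
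\item[(ii)] In general, $t^d\Lambda(V)\subset\Lambda(\Res V)\subset t^{-d}\Lambda(V)$.
\end{itemize}
\end{lema}

\begin{proof}
By (S2), the level filtration in (i) is the monodromy filtration of $N$. This proves (i). For (ii), let $h'$ be the product of the outer and inner cocharacters. Choose a maximal torus of $\Pi_b^\sigma$ containing its image. Since $\bar h_b$ is central in $(\Pi_b/U_b)^\sigma$, we may choose $h_b$ in this torus. The cocharacter $h_bh'^{-1}$ has the same weights on $V$ as on its semisimplification, and these lie in $[-d,d]$ by (i).
\end{proof}

\section{The limit category}\label{sec:limit}

Let $\Cc$ be an arithmetic modular category. We assume that it is not semisimple, since otherwise (F) is trivial. By density, the operad $\Pi$ acts on $\Cc$.

Letting $\gamma\in\PaB$ act by $\sigma_t(\gamma)$, we obtain a braided category $\Cc_t$ over $K$, with the same abelian category and the same functor $\ot$ as $\Cc\ot K$. Its double braiding is obtained from that of $\Cc$ by raising the unipotent part to the power $t^2$. So it has the same transparent objects, and it has the twist $\theta_s\exp(t^2N)$. The zigzag composites of a projective generator are Laurent polynomials in $t$ and are invertible at $t=1$, so $\Cc_t$ is rigid. Thus $\Cc_t$ is modular over $\overline K$.

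Let $X$, $\mu$ and $e$ be as in Section \ref{sec:twist} for the category $\Cc_t$. The simple object $X$ is defined over $\ku$. By Proposition \ref{socle}, the class $t^{-2d}e$ is defined over $\ku$ as well. Hence \eqref{e} shows that, for every projective $A\in\Cc$,
\begin{equation}\label{pairing}
\Hom_\Cc(\uno,A)\times\Hom_\Cc(A,\uno)\to\ku,\qquad (u,v)\mapsto t^{2d}\mu(uv),
\end{equation}
is a perfect pairing with values in $\ku$.

\subsection{An integral form}

A \emph{word} is a parenthesized tensor product of letters $\uno,X,X^*$. It is projective unless all its letters are $\uno$. The spaces $\Phi(A)=\Hom(X,A)$, for the rearrangements $A$ of a word with $n$ letters, form a representation of $\Pi(n)$. For words $A,B$ let $\Ac(A,B)$ be the set of morphisms $f:A\to B$ of $\Cc_t$ such that
$$(f\ot\id_C)\,\Lambda\Phi(A\ot C)\subset\Lambda\Phi(B\ot C)\qquad\text{for all words }C.$$
These sets contain the morphisms $\sigma_t(\gamma)$. So they form an $\Oc$-linear braided monoidal subcategory $\Ac$ of $\Cc_t$.

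\begin{prop}\label{integral}
The category $\Ac$ is a ribbon category. For projective words $A,B$, the module $\Ac(A,B)$ is a lattice in $\Hom_{\Cc_t}(A,B)$, and it is dual to $\Ac(B,A)$ under $\mu$. Moreover $\Ac(X,A)=\Lambda\Phi(A)$.
\end{prop}

\begin{proof}
Let $A$ be a projective word. The natural maps
$$\Hom(\uno,A)\ot\Phi(\uno\ot C)\to\Res\Phi(A\ot C)\to\Hom(A,\uno)^*\ot\Phi(\uno\ot C)$$
are morphisms of representations of the product of the inner and outer groupoids. The inner full twist is $\theta_A$ up to a scalar. So Lemma \ref{res}(ii) gives
\begin{equation}\label{cups}
t^d\Lambda\Hom(\uno,A)\subset\Ac(\uno,A),\qquad t^d\Lambda\Hom(A,\uno)\subset\Ac(A,\uno).
\end{equation}
The pairing \eqref{pairing} is invariant under braids. Hence the two lattices on the left of these inclusions are dual to each other under $\mu$.

For $A=X\ot X^*$ they have rank one, and $\mu(\coev\circ\ev)=1$. So, after rescaling them inversely, both $\coev$ and $\ev$ belong to $\Ac$. The other two duality maps are obtained from these by the braiding and the scalar $\theta_X$. Thus $\Ac$ is a ribbon category, and it is closed under partial traces. Since $\Ac(X,X)=\Ac(X^*,X^*)=\Oc$, the trace $\mu$ takes values in $\Oc$ on $\Ac(A,A)$. This forces equality in \eqref{cups}. The assertion on $\Ac(A,B)\cong\Ac(\uno,B\ot A^*)$ follows by duality.

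Finally, the definition gives $\Ac(X,A)\subset\Lambda\Phi(A)$, and it shows that $\Ac(A,X)$ lies in the dual lattice of $\Lambda\Phi(A)$. As $\Ac(X,A)$ and $\Ac(A,X)$ are dual, equality holds.
\end{proof}

Let $\Pc$ be the additive and idempotent completion of the category of projective words in $\Ac$. It is a Krull--Schmidt category. Put
$$Y=\uno\oplus X\oplus X^*,\qquad D=\FPdim Y.$$

\begin{lema}\label{finite}
The category $\Pc$ has finitely many indecomposable objects. For every nonzero $Q\in\Pc$, all of them are summands of $Y^n\ot Q$ when $n$ is large.
\end{lema}

\begin{proof}
By Proposition \ref{integral}, the multiplicity of $X$ as a summand of an object $Q$ is the rank of $\Pc(X,Q)$. Since $X^*$ is a summand of $X^*\ot X\ot X^*$, every indecomposable $Q$ is a summand of $X\ot A$ for some word $A$. By duality, $X$ is then a summand of $Q\ot A^*$. Hence
$$p(Q,Q')=[Y\ot Q:Q']\,\frac{\FPdim Q'}{D\,\FPdim Q}$$
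defines an irreducible aperiodic Markov chain on the indecomposable objects. Here dimensions are taken in $\Cc_t$.

The morphism $\coev\ot\id$ is a split monomorphism on $X\ot A$, hence on $Q$. So $Q$ is a summand of $X\ot X^*\ot Q$. The Perron--Frobenius theorem, applied in the tensor subcategory of $\Cc_t$ generated by $X$, gives $c>0$ with $\dim\Phi(Y^n)\ge cD^n$ for all $n\ge1$. Therefore the return probabilities satisfy $p_{n+1}(Q,Q)\ge c/D$ for every $Q$. For an irreducible aperiodic chain, $\sum_Q\lim_np_n(Q,Q)\le1$. So there are finitely many states, and the transition matrix is primitive.
\end{proof}

\subsection{The special fibre}

Let $\Cc_0$ be the finite abelian category of contravariant linear functors from $\Pc/t$ to finite-dimensional vector spaces. Its projective objects form $\Pc/t$. Extend the tensor product right exactly to $\Cc_0$, together with the braiding and the twist. The Perron--Frobenius argument in the next proof is adapted from \cite{KMMZ}; see also \cite{St}.

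\begin{lema}\label{tensor}
$\Cc_0$ is a finite ribbon category, and $X$ is a simple projective object of it.
\end{lema}

\begin{proof}
For projective $Q,Q'$ we have $(M\ot Q)(Q')=M(Q'\ot Q^*)$, since both sides are right exact in $M$ and agree on projectives. So $\Ac(-,\uno)/t$ is a unit object, and $-\ot Q$ is exact. By Lemma \ref{finite} this functor is faithful when $Q$ is a generator. By Proposition \ref{integral}, $\Cc_0$ is the category of modules over a symmetric algebra, and every nonzero map from a projective object to $X$ splits. So $X$ is simple, and it is a summand of $M$ whenever $M(X)\ne0$.

Choose positive numbers $r_Q$ such that $\sum r_Q[Q]$ is an eigenvector of $Y\ot-$ with eigenvalue $D$. Put $|M|=\sum r_Q\dim M(Q)$, so that $|M\ot Y|=D|M|$. Write $M$ as the sum of a projective object and an object $M'$ without projective summands, and put $\nu(M)=|M'|$. Then $\nu(M\ot Y^n)\le D^n\nu(M)$. If equality holds for all $n$, then $X$ is never a summand of $M'\ot Y^n$, and so $M'=0$. Now for every $M$ and $n$,
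$$\sum_Qr_Q\,\nu(M\ot Q\ot Y^n)=D^n\sum_Qr_Q\,\nu(M\ot Q).$$
So equality holds in each term, and $M\ot Q$ is projective.

It follows that tensoring with a projective generator splits every short exact sequence. Since this functor is exact and faithful, $\ot$ is exact. Projective objects are dualizable, so $\Cc_0$ is rigid. An endomorphism of $\uno$ acts on $X$, and hence on every projective object, by one scalar. So $\End(\uno)=\ku$.
\end{proof}

The lattices $\Ac(A,B)$ are stable under rescaling of $t$. Hence $\Ac/t$ is a graded category, and the functor $\ot$ respects the grading. The associator need not be homogeneous. We can thus speak of graded objects of $\Cc_0$ and of their tensor products. Simple objects and indecomposable projective objects have gradings, unique up to shift. The operad $\Pi$ acts on the words of $\Cc_0$, with $\gamma$ acting by $\sigma_t(\gamma)$ modulo $t$, and $\Hom(M,A)$ is a graded representation for every graded $M$.

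From now on $\Phi=\Hom(X,-)$ and $N$ refer to $\Cc_0$; we still have $N^{d+1}=0$. The \emph{socle endomorphism} of an indecomposable projective object maps its top isomorphically to its socle. It is unique up to a scalar, and therefore homogeneous.

\begin{prop}\label{limit}
The following assertions hold.
\begin{itemize}
\item[(i)] $\Phi(A)$ is pure of level $0$ for every word $A$.
\item[(ii)] The socle endomorphism of the projective cover of $\uno$ has degree $2d$.
\item[(iii)] The transparent objects of $\Cc_0$ form a semisimple category.
\item[(iv)] If $\Cc_0$ has \textup{(F)}, then so does $\Cc$.
\end{itemize}
\end{prop}

\begin{proof}
Part (i) follows from Proposition \ref{integral}. For (ii), the endomorphism $\coev\circ\ev$ of $X\ot X^*$ in $\Ac$ is $t^{2d}$ times a morphism defined over $\ku$. Its reduction is nonzero, factors through $\uno$, and has degree $2d$.

For (iii), let $s(M)$ be the scalar by which a loop labelled $M$ acts on $X$ in $\Cc_0$. It is multiplicative, and by \eqref{X} it is nonzero on nonzero projective objects. A transparent object $M\ne0$ therefore has $\dim M=s(M)=s(M\ot X)/s(X)\ne0$. So the tensor category of transparent objects has a projective object of nonzero dimension, and it is semisimple.

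For (iv), let $L$ be a composition factor of a word $A$ in $\Cc_t$. Its projective cover is a summand of $L\ot X\ot X^*$, which is a summand of $A\ot X\ot X^*$. So the tensor subcategory generated by $X$ is a sum of blocks of $\Cc_t$, and it is the category of modules over the generic fibre of $\Pc$. Its principal block is that of $\Cc\ot K$. Now apply Lemma \ref{generize}.
\end{proof}

\section{Koszulity of the principal block}\label{sec:koszul}

In this section all objects belong to $\Cc_0$.

\subsection{Positivity of the grading}

We first show that morphisms from $\uno$ can be detected in braid group representations. Let $\beta_i$ be the automorphism of $M\ot Y^n$ which takes the $i$-th copy of $Y$ once around $M$, passing in front of the other strands. Let $M^{\mathrm{tr}}$ be the largest transparent subobject of $M$.

\begin{lema}\label{density}
Let $\pi:M\to M'$ be an epimorphism. Assume that, for every $n$, the map $\Phi(\pi\ot\id_{Y^n})$ has a section commuting with $\beta_1,\dots,\beta_n$. Then every morphism $\uno\to M'$ lifts to $M$.
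\end{lema}

\begin{proof}
Let $J_n\subset M\ot Y^n$ be the common kernel of the $\beta_i-\id$, and put $\bar J_n=J_n/(M^{\mathrm{tr}}\ot Y^n)$. Then $J_{n+1}$ is the kernel of the restriction $g$ of $\beta_{n+1}-\id$ to $J_n\ot Y$.

Since $Y$ generates $\Cc_0$, the transpose $M\to M\ot Y\ot Y^*$ of $\beta_1-\id$ has kernel $M^{\mathrm{tr}}$. Up to a braiding of the target, the transpose of $\beta_{n+1}-\id$ is the tensor product of this map with $\id_{Y^n}$. So the transpose of $g$ embeds $\bar J_n$ in $\operatorname{im}(g)\ot Y^*$. Hence $\FPdim\operatorname{im}(g)\ge D^{-1}\FPdim\bar J_n$, and
$$\FPdim\bar J_{n+1}\le(D-D^{-1})\FPdim\bar J_n .$$

Let $M''$ be the cokernel of $M^{\mathrm{tr}}\to M'^{\,\mathrm{tr}}$. By hypothesis, the image of $\Phi(J_n)$ contains $\Phi(M'^{\,\mathrm{tr}}\ot Y^n)$. So $\Phi(M''\ot Y^n)$ is a subquotient of $\Phi(\bar J_n)$, and its dimension is $o(D^n)$. Choose $j$ such that $X\ot Y^j$ is a generator. Then $\dim\Phi(M''\ot Y^{n+j})$ is at least the length of $M''\ot Y^n$, which is at least a positive constant times $D^n\FPdim M''$. Hence $M''=0$, and the assertion follows from Proposition \ref{limit}(iii).
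\end{proof}

\begin{lema}\label{ss}
For every projective word $A$, the object $M=N^dA$ is semisimple.
\end{lema}

\begin{proof}
We have $M^*\cong N^d(A^*)$. Apply Lemma \ref{res}(i) to $\Phi(A\ot A^*\ot Y^n)$, first with the letters of $A$ as inner strands and then with those of $A^*$. It shows that $\Phi(M\ot M^*\ot Y^n)$ is a semisimple representation of the pure braid group on $n+2$ strands. For a quotient $M_1$ of $M$, the same then holds for the subrepresentation $\Phi(M\ot M_1^*\ot Y^n)$. So Lemma \ref{density} applies to $M\ot M_1^*\to M_1\ot M_1^*$. The coevaluation of $M_1$ lifts, which means that $M\to M_1$ splits.
\end{proof}

Let $E$ be the basic algebra of the principal block of $\Cc_0$.

\begin{prop}\label{positive}
The indecomposable projective objects of the principal block can be graded so that the following assertions hold.
\begin{itemize}
\item[(i)] $E=E_0\oplus\dots\oplus E_{2d}$, the algebra $E_0$ is semisimple, and all socle endomorphisms have degree $2d$.
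\item[(ii)] If $L$ is the top of one of these objects and $A$ is a projective word, then $\Hom(L,A)$ is pure of level $d$.
\end{itemize}
\end{prop}

\begin{proof}
Fix a word $C$. The functor $A\mapsto\Phi(A\ot C)$ on projective words is graded, and the outer groupoid acts on it by natural transformations. Subtract from its grading the grading given by the outer cocharacter. The new graded functor is represented by a graded lift of $X\ot C^*$. Its level for the inner groupoid is the level of $\Res\Phi(A\ot C)$. Every indecomposable projective $Q$ is a summand of some $X\ot C^*$. So by Lemma \ref{res}(i) it has a grading such that, for all $A$,
\begin{equation}\label{range}
\Hom(Q,A)\text{ has levels in }[-d,d],\text{ and its part of level }d\text{ is }\Hom(Q,N^dA).
\end{equation}

Let $a_Q$ be the degree of the socle endomorphism of $Q$. Choose a homogeneous linear form on $\End(Q)$ that is nonzero on this endomorphism. Since $E$ is symmetric, this form pairs $\Hom(Q,Q')$ perfectly with $\Hom(Q',Q)$, in total degree $a_Q$. The same is true with $a_{Q'}$, so $a_Q=a_{Q'}$ whenever $\Hom(Q,Q')\ne0$. By Proposition \ref{limit}(ii), $a_Q=2d$ on the principal block.

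Precomposition with a morphism of degree $a$ raises the level by $a$. Since $A$ is injective, $\Hom(L,A)$ is the image of the socle endomorphism acting on $\Hom(Q,A)$. So \eqref{range} gives (ii). It also shows that no nonzero morphism $Q\to Q'$ has degree greater than $2d$. A morphism of degree $2d$, followed by an embedding of $Q'$ in a word $A$, has image in $N^dA$. By Lemma \ref{ss} this image is semisimple. So $E_{2d}$ is spanned by the socle endomorphisms. By the perfect pairing, $E$ has no negative degrees and $E_0$ is spanned by the identities of the objects $Q$.
\end{proof}

\subsection{An upper bound for the degrees}

Let $L,L'$ be simple objects of the principal block, graded as in Proposition \ref{positive}. Write $L'\langle w\rangle$ for $L'$ placed in degree $w$.

\begin{prop}\label{bound}
If $i\ge1$ and there is a nonzero class $x\in\Ext^i(L,L'\langle w\rangle)$ in the category of graded objects, then $w\le i+1$.
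\end{prop}

\begin{proof}
Put $m=i+2$ and $W=X^{3m}$, and let $B=X\ot Y^j$ be a projective generator. Consider
$$A=B\ot W\ot B\ot\dots\ot W\ot B,$$
with $m$ copies of $W$. We regard $A$ as a word with $n$ letters, each equal to $X$ or $Y$. For objects $M,M'$ define a representation of $\Pi(n)$ by
$$\Hc(M,M')=\Hom_\ku\big(\Hom(M',A),\Hom(M,A)\big).$$
It is a lisse sheaf on $C_n$ over $\Sb$. Let $\jmath:C_n\to\mathbb A^n/\mathbb G_a$ be the inclusion.

The diagonal strata of $\mathbb A^n/\mathbb G_a$ correspond to partitions of the letters into clusters. At a base point adapted to such a partition, $A$ is the tensor product of words $A_1,\dots,A_s$ formed by the clusters. Consider the subspace of $\Hc(M,M')$ consisting of the maps that are linear over $\End(A_1)\ot\dots\ot\End(A_s)$. It is fixed by the inner groupoids, it is preserved by the outer groupoid, and it decreases when clusters merge. So these subspaces are the stalks of a constructible subsheaf
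$$\Gc(M,M')\subset\jmath_*\Hc(M,M').$$
Every morphism $M\to M'$ gives a global section of this sheaf.

Next we choose a linear subspace $\Vb\cong\mathbb A^m$ of $\mathbb A^n/\mathbb G_a$ over $\Sb$. It has coordinates $y_1,\dots,y_m$, and we put $y_0=0$. All letters of the $a$-th copy of $B$, for $0\le a\le m$, are placed at $y_a$. The $k$-th letter of the $a$-th copy of $W$, for $1\le a\le m$, is placed at
$$y_{a-1}+c_{a,k}(y_a-y_{a-1}),\qquad 0<c_{a,1}<\dots<c_{a,3m}<1 .$$
Here the $c_{a,k}$ are real numbers in the coordinate ring of $\Sb$. We require that they are distinct modulo $p$, and that modulo $p$ no affine transformation takes three of the $c_{a,k}$ to three of the $c_{a',k}$ for $a\ne a'$. Such numbers exist: every element of $\overline{\mathbb F}_p$ is the residue of some $\zeta+\zeta^{-1}$, with $\zeta$ a root of unity of order prime to $p$, and $p\mathbb Z_{(p)}$ is dense in $\mathbb R$. We may assume that $\phi$ fixes the $c_{a,k}$. Let $\Vb^\circ$ be the complement of the zero section.

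\begin{claim}\label{exact}
The functor $M'\mapsto\Gc(M,M')|_{\Vb^\circ}$ is exact.
\end{claim}

\begin{proof}[Proof of Claim]
At a point of $\Vb^\circ$ we have $y_a\ne y_{a-1}$ for some $a$. The $3m$ letters of the $a$-th copy of $W$ then have distinct positions. At most $m+1$ of these positions are among $y_0,\dots,y_m$, and at most $2(m-1)$ others are shared with other copies of $W$. So some letter $X$ is a cluster by itself. At this point $\Hom(M',A)\cong\Hom(X^*\ot M',A_2\ot\dots\ot A_s)$, compatibly with the endomorphisms of the clusters. The claim follows, because $X^*\ot-$ splits all short exact sequences.
\end{proof}

The connecting homomorphisms therefore define a map
\begin{equation}\label{embed}
\Ext^i(M,M')\to H^i\big(\Vb^\circ(\mathbb C),\Gc(M,M')\big).
\end{equation}

\begin{claim}\label{inj}
The map \eqref{embed} is injective.
\end{claim}

\begin{proof}[Proof of Claim]
We show that it becomes bijective after restriction to the real simplex $\Delta=\{0\le y_1\le\dots\le y_m=1\}$. The open faces of $\Delta$ are indexed by the nonempty sets $J=\{a:y_{a-1}<y_a\}$. On the face $J$, with $s=|J|$, there are $s+1$ clusters which are projective generators. They are separated by copies of $W$ whose letters are isolated, and $\End(X)=\ku$. So the stalk is the space $\Gc_J(M,M')$ of transformations
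$$\Hom(M',U_0\ot W\ot U_1\ot\dots\ot W\ot U_s)\to\Hom(M,U_0\ot W\ot U_1\ot\dots\ot W\ot U_s)$$
that are natural in the projective objects $U_0,\dots,U_s$. The maps $\Gc_J\to\Gc_{J'}$, for $J\subset J'$, are given by substitutions $U\mapsto U'\ot W\ot U''$. The same formula gives $\Gc_\emptyset(M,M')=\Hom(M,M')$. Let $\mathcal K_m(M,M')$ be the total complex of the cube $J\mapsto\Gc_J(M,M')$, with $J$ in degree $|J|$. It is the cellular complex computing $H^\bullet(\Delta,\Gc(M,M'))$, augmented by $\Hom(M,M')$.

For fixed $J$, the spaces $\Gc_J(M,M')$ are the morphism spaces of a category, and they are left exact in $M'$. Substituting $U_s\ot T^*$ for $U_s$ extends the functors $-\ot T$ to this category. It thereby becomes a right $\Cc_0$-module category, compatibly with the inclusions $J\subset J'$. In particular $\Gc_J(M\ot T^*,M'')\cong\Gc_J(M,M''\ot T)$. Hence, for $m\notin J$,
$$\Gc_{J\cup\{m\}}(M,M')=\int_U\Gc_J\big(M\ot(W\ot U)^*,\,M'\ot(W\ot U)^*\big)\cong\Gc_J(M,M'\ot I),$$
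where $I=\int_U(W\ot U)^*\ot(W\ot U)$ and the ends are over projective $U$. This isomorphism is natural in $J$, and the map $\Gc_J\to\Gc_{J\cup\{m\}}$ is induced by the coevaluation $\uno\to I$. By induction on $m$,
$$\mathcal K_m(M,M')\cong\Hom\big(M,\,M'\ot[\uno\to I]^{\ot m}\big).$$

Since $\uno\to I$ is a monomorphism, the complex $[\uno\to I]^{\ot m}$ is exact below degree $m$. So is $\mathcal K_m(M,M')$ when $M'$ is injective. By Claim \ref{exact}, the groups $H^k(\Delta,\Gc(M,-))$ form a $\delta$-functor. We have shown that it equals $\Hom(M,-)$ for $k=0$, and that it vanishes on injective objects for $0<k\le m-2=i$. So it agrees with $\Ext^k(M,-)$ for $k\le i$.
\end{proof}

It remains to show that \eqref{embed} kills $x$ if $w>i+1$. For graded $M,M'$ the representation $\Hc(M,M')$ is graded, and the stalks of $\Gc(M,M')$ are graded subspaces. They need not carry an action of Frobenius, so we enlarge them.

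Let $\mathbf G$ be the pro-algebraic group whose representations are the vector spaces with an automorphism $\phi$ of integral weights. It is a product $\Gm\times\mathbf G_0$, where $\mathbf G_0$ corresponds to weight $0$. It acts on the operad $\Pi$, extending $\sigma$. A graded representation $V$ induces a representation $\widetilde V=\ku[\mathbf G_0]\ot V$ of $\Pi(n)\rtimes\mathbf G$, which is a union of lisse Weil sheaves. If $V$ is pure of level $w$, then these sheaves are pure of weight $-w$, because $\bar h_b$ is $\mathbf G$-invariant.

The inner and outer groupoids are $\mathbf G$-stable. So tensoring the stalks of $\Gc$ with $\ku[\mathbf G_0]$ defines a subsheaf $\widetilde\Gc\subset\jmath_*\widetilde\Hc$, which is a union of constructible Weil sheaves. The functor $\widetilde\Gc(M,-)|_{\Vb^\circ}$ is exact. Evaluation at $1\in\mathbf G_0$ is a morphism of the underlying sheaves $\widetilde\Gc\to\Gc$.

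Represent $x$ by an exact sequence of graded objects and apply $\widetilde\Gc(L,-)$. The $\phi$-invariant section $1\ot\id_L$ of $\widetilde\Gc(L,L)$ then gives a $\phi$-invariant class $\xi\in H^i(\Vb^\circ,\Fc)$, for some constructible Weil subsheaf $\Fc\subset\widetilde\Gc(L,L'\langle w\rangle)$. This class maps to the image of $x$ under \eqref{embed}. By Proposition \ref{positive}(ii), the representation $\Hc(L,L'\langle w\rangle)$ is pure of level $w$. So by (S2) the special fibre of $\Fc$ has weights $\le-w$. Consider
$$H^i(\Vb^\circ,\Fc)\to H^{i+1}_{\{0\}}(\Vb,\Fc)\to H^{i+1}(\Sb,Rf_!\Fc)=H^{i+1}_c(\Vb_{\overline{\mathbb F}_p},\Fc),$$
where $f:\Vb\to\Sb$ is the projection. By (S2) the last group has weights $\le i+1-w$. If $w>i+1$, the invariant class $\xi$ maps to zero there. By base change it also maps to zero in $H^{i+1}_c(\Vb(\mathbb C),\Fc)$.

Finally, $\Fc$ is constructible for an arrangement of linear subspaces. Hence $H^i(\Vb(\mathbb C),\Fc)=0$, and cohomology with support at $0$ equals cohomology with compact support. So $H^i(\Vb^\circ(\mathbb C),\Fc)\to H^{i+1}_c(\Vb(\mathbb C),\Fc)$ is injective, and $\xi$ vanishes on $\Vb^\circ(\mathbb C)$. By Claim \ref{inj} this forces $x=0$.
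\end{proof}

\begin{teo}\label{koszul}
The algebra $E$ is Koszul.
\end{teo}

\begin{proof}
Let $x$ be as in Proposition \ref{bound}. By Proposition \ref{positive}(i) we have $w\ge i$. The proof of Proposition \ref{bound} uses only the graded action of $\Pi$ on words, the purity of $\Hom(L,A)$ and $\Hom(L',A)$ of the same level, and the facts that $X$ is simple projective and $B$ is a projective generator. So it applies to $\Cc_0\boxtimes\Cc_0$, with the letters $X\boxtimes X$ and $Y\boxtimes Y$ and the objects $L\boxtimes L$ and $L'\boxtimes L'$. The class $x\boxtimes x$ is nonzero, and therefore $2w\le2i+1$. Hence $w=i$.
\end{proof}

\section{Finite generation}\label{sec:fg}

Let $G$ be the sum of the simple objects of the principal block of $\Cc_0$, and let $R=\Ext^\bullet(G,G)$ be the Koszul dual of $E$. By Theorem \ref{koszul} and \cite{BGS}, it is generated by $R_0$ and $R_1$, and it has global dimension $2d$. By Proposition \ref{positive}(i), every simple summand of $R_0$ has projective dimension exactly $2d$.

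Put $\mathsf H=H^\bullet(\Cc_0)$, and let $\epsilon\in R_0$ be the idempotent of $\uno$, so that $\mathsf H=\epsilon R\epsilon$. The map $x\mapsto x\ot G$ embeds $\mathsf H$ in the graded center of $R$. We shall prove that $R$ is finite over the central subalgebra $\mathsf H^{\mathrm{even}}$.

\subsection{A polynomial identity}

The next proof compares factorial with exponential growth, a device used in a related setting in \cite{EP}.

\begin{lema}\label{PI}
The algebra $R$ satisfies a polynomial identity.
\end{lema}

\begin{proof}
Put $M=G\ot G^*$, so that $R=\Ext^\bullet(\uno,M)$. Let $f_1,\dots,f_n$ be even classes and $\pi$ a permutation. The product $f_{\pi(1)}\cdots f_{\pi(n)}$ is the image of $f_1\ot\dots\ot f_n$ under a morphism $M^n\to M$ depending only on $\pi$, namely a braid followed by the multiplication. The dimension of $\Hom(M^n,M)$ grows at most exponentially. So for large $n$ these $n!$ morphisms are linearly dependent, and $R^{\mathrm{even}}$ satisfies a multilinear identity. Since $R$ is a finite module over $R^{\mathrm{even}}$, it also satisfies a polynomial identity.
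\end{proof}

\subsection{Finite-dimensional modules}

In this subsection, modules are right $R$-modules graded by parity. A simple module is \emph{trivial} if it is killed by $R_{>0}$.

Let $\Dc$ be the category of modules over $\ku[u^{\pm1}]$, with $u$ of degree $2$, in the ind-completion of the dg category $D^b(\Cc_0)$. It is a braided tensor triangulated category, and it is the product of factors indexed by the blocks. The objects of $\Cc_0$ are compact dualizable generators. For $M\in\Dc$ we have the $R$-module $H(M)=\Hom(G,M\oplus M[1])$.

Let $\Dc^{\mathrm{gr}}$ be defined in the same way from graded objects, where $u$ has the internal degree of $R_2$. Tensoring with a graded object of $\Cc_0$ is defined on $\Dc^{\mathrm{gr}}$, compatibly with the forgetful functor $\Dc^{\mathrm{gr}}\to\Dc$. By Koszul duality, the principal factor of $\Dc^{\mathrm{gr}}$ is the derived category of $R$-modules. Under this equivalence $G$ corresponds to $R$, the functor $H$ is total cohomology up to shifts of parity, and the indecomposable projective objects correspond to the trivial simple modules. We regard $R$-modules as objects of $\Dc$ in this way.

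\begin{lema}\label{torsion}
Let $M$ be a complex of $R$-modules whose cohomology is a union of finite-dimensional modules with trivial composition factors. Then $M$ lies in the localizing subcategory generated by the trivial simple modules.
\end{lema}

\begin{proof}
The trivial simple modules are compact, so the projection $\Upsilon$ onto this subcategory preserves coproducts. Thus $\Upsilon=-\ot^L_R\Upsilon(R)$. The object $\Upsilon(G)$ is represented by the minimal projective resolution of $G$. This resolution is linear, so $\Upsilon(R)$ has only one nonzero cohomology module. Since $R$ has finite global dimension, $\Upsilon$ has finite cohomological amplitude. The map $\Upsilon\to\id$ is an isomorphism on each cohomology module of $M$, and hence on $M$.
\end{proof}

The next lemma would be immediate if we already knew that $R$ is finite over its center. Its proof is modelled on the splitting of objects with disconnected support \cite{Ba}.

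\begin{lema}\label{link}
If $S$ is a finite-dimensional nontrivial simple module, then $\Ext^\bullet_R(R_0,S)=0$.
\end{lema}

\begin{proof}
For a simple object $L\in\Cc_0$, the module $H(L\ot S)$ is finite-dimensional, by duality and induction on the length of $L^*\ot G$. Let $\Sigma$ be the finite set of composition factors of these modules, together with their parity shifts. Since the simple objects generate $\Dc$, for every $M\in\Dc$ the module $H(M\ot S)$ is a union of finite-dimensional modules with composition factors in $\Sigma$.

By the Chinese remainder theorem there is an even element $g\in1+R_{>0}$ that kills all nontrivial members of $\Sigma$. Let $C$ be the cone of $g:G\to G$. Let $\mathcal I$ be the localizing subcategory of $\Dc$ generated by the compact objects $L\ot C$. There is a localization triangle
$$S'\to S\to S''\to S'[1],\qquad S'\in\mathcal I,\quad S''\in\mathcal I^\perp .$$
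The generators of $\mathcal I$ lift to $\Dc^{\mathrm{gr}}$, so this triangle lifts too. Both $\mathcal I$ and $\mathcal I^\perp$ are tensor ideals, so the triangle is obtained by tensoring the one for $\uno$ with $S$. In particular $S''$ has the form $M\ot S$.

Since $S''$ is orthogonal to $C$, the element $g$ acts bijectively on $H(S'')$. So all composition factors of $H(S'')$ are trivial. By Lemma \ref{torsion}, the principal component of $S''$ lies in the localizing subcategory generated by the projective objects of $\Cc_0$.

On the other hand, $g$ acts as the identity on $\Hom^\bullet(P,G)$ for every projective $P$. So $\Hom^\bullet(P,L\ot C)=\Hom^\bullet(L^*\ot P,C)=0$, and hence $\Hom^\bullet(P,S')=0$. It follows that the principal component of the triangle splits. Then $H(S'')$ is a summand of $S$, so it is zero. Thus $S$ is the principal component of $S'$, and $\Hom^\bullet(P,S)=0$ for all projective $P$. This is the assertion.
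\end{proof}

\begin{lema}\label{nonzero}
The ideal $\mathsf H^{\mathrm{even}}_{>0}$ does not kill any finite-dimensional nontrivial simple module $S$.
\end{lema}

\begin{proof}
Choose a simple summand $L$ of $G$ with $\Hom^\bullet(L,S)\ne0$. Let $M$ be the principal component of $L^*\ot S$. It is a complex of $R$-modules with finite-dimensional cohomology, and $\Hom^\bullet(R_0,M)=0$ by Lemma \ref{link} and duality.

Suppose that some cohomology module of $M$ has a trivial composition factor, and take the lowest such module. By Lemma \ref{link} it has a trivial submodule, and all lower cohomology modules are orthogonal to $R_0$. This gives $\Hom^\bullet(R_0,M)\neq0$, a contradiction. So all composition factors of $H(M)$ are nontrivial.

We have $H(M)\epsilon=\Hom^\bullet(\uno,L^*\ot S)\cong\Hom^\bullet(L,S)$ as modules over $\mathsf H^{\mathrm{even}}$, and the last space is a nonzero summand of $S$. So $S_1\epsilon\ne0$ for some composition factor $S_1$ of $H(M)$. Since $S_1$ is nontrivial, some even $r\in R_{>0}$ acts on it as the identity. Then $\epsilon r\epsilon\in\mathsf H^{\mathrm{even}}_{>0}$ acts as the identity on $S_1\epsilon$, so it does not kill $S$.
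\end{proof}

\subsection{Proof of the main theorems}

\begin{teo}\label{F}
The category $\Cc_0$ has property \textup{(F)}.
\end{teo}

\begin{proof}
The algebra $\bar R=R/\mathsf H^{\mathrm{even}}_{>0}R$ is finitely generated, and it satisfies a polynomial identity by Lemma \ref{PI}. So its simple modules are finite-dimensional and its Jacobson radical is nilpotent \cite[\S6.3]{Ro}. An ungraded simple module, added to its twist by the parity automorphism, is graded by parity. Hence Lemma \ref{nonzero} shows that $\bar R_{>0}$ kills every simple module. So $\bar R_{>0}$ is nilpotent and $\bar R$ is finite-dimensional.

By the graded Nakayama lemma, $R$ is a finite $\mathsf H^{\mathrm{even}}$-module. By the Artin--Tate lemma, the algebra $\mathsf H^{\mathrm{even}}$ is finitely generated. For simple $M$, the module $H^\bullet(\Cc_0,M)$ is zero or a summand of $R$. Finite generation for all $M$ follows by induction on the length.

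Now localize $R$ at the maximal ideal $\mathsf H^{\mathrm{even}}_{>0}$. The resulting ring contains $R$ and is finite over a central noetherian local ring. Its simple modules are the summands of $R_0$, and they all have projective dimension $2d$. Such a ring is homologically homogeneous, and hence semiprime, by a theorem of Brown and Hajarnavis \cite{BH}. If $x\in\mathsf H$ has odd degree, then $x\ot G$ is graded-central and has square zero. It generates a nilpotent ideal, so $x=0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
By Theorem \ref{F} and Proposition \ref{limit}(iv), every arithmetic modular category has (F). By Proposition \ref{arith}, every modular category has (F). Now apply Lemma \ref{reduce}.
\end{proof}

\section{Examples and Applications}\label{sec:appl}

Let $\ku$ again be any algebraically closed field of characteristic zero.

\subsection{Hopf algebras and braided Hopf algebras}

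Theorem \ref{A} applies to the comodules over any Hopf algebra in a finite braided tensor category, and so to the Hopf algebras reconstructed in \cite{LM}. For ordinary algebras it gives the following result.

\begin{cor}
Let $H$ be a finite-dimensional Hopf algebra over a field of characteristic zero, and let $B$ be a finite-dimensional Hopf algebra in the category of Yetter--Drinfeld modules over $H$. Then the cohomology rings of $H$ and of $B$ are finitely generated.
\end{cor}

\begin{proof}
We may extend scalars. The assertion for $H$ is Theorem \ref{A}. By Shapiro's lemma, $H^\bullet(B,\ku)$ is the cohomology of the bosonization $B\#H$ with coefficients in a finite-dimensional coinduced module. So it is finite over the finitely generated algebra $H^\bullet(B\#H,\ku)$.
\end{proof}

In characteristic zero, Theorem \ref{A} also removes the finiteness hypothesis from the theory of support varieties in \cite{BPW}. By \cite{Be}, it implies that the Hochschild cohomology of every finite tensor category is finitely generated.

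\subsection{Deformations and twists}

\begin{prop}\label{first}
Every first order bialgebra deformation of a finite-dimensional Hopf algebra $H$ is isomorphic to one obtained from the trivial deformation by a cocycle twist of the product and a Drinfeld twist of the coproduct.
\end{prop}

\begin{proof}
The Gerstenhaber--Schack bicomplex $\Hom_\ku(H^{\ot a},H^{\ot b})$, with $a,b\ge0$, computes $H^\bullet(D(H),\ku)$, see \cite{Ta}. A deformation over $\ku[\varepsilon]/\varepsilon^2$ is given by a normalized cocycle with components of bidegree $(2,1)$ and $(1,2)$. By Theorem \ref{B} it is the coboundary of a normalized cochain $(\alpha,\beta,\gamma)$, of bidegrees $(2,0)$, $(1,1)$ and $(0,2)$. The components of this coboundary in bidegrees $(3,0)$ and $(0,3)$ vanish. This says that $1+\varepsilon\alpha$ is a multiplicative $2$-cocycle and that $1+\varepsilon\gamma$ is a twist. The other two components say that, up to signs, the deformation is obtained from these twists and the change of basis $\id+\varepsilon\beta$.
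\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $V$ be a smooth irreducible locally closed subset of the variety of Hopf algebra structures on $\ku^n$. Let $\widetilde V$ be the variety of triples $(H,J,g)$, where $H\in V$, the element $J\in D(H)^{\ot2}$ is invertible and counital, and $g\in GL_{n^2}$. It is smooth and irreducible. Let $\pi$ be the morphism which assigns to a triple the structure constants, in the basis $g$, of the quasitriangular quasi-bialgebra $D(H)^J$.

Twisting the product or the coproduct of $H$ changes $D(H)$ by a twist \cite{MO}. So by Proposition \ref{first}, at every point of $\widetilde V$ the kernel of $d\pi$ maps onto the tangent space of $V$. By generic smoothness, a general fibre of $\pi$ is smooth, with tangent spaces $\ker d\pi$. Its image therefore contains a dense open subset of $V$, on which all doubles are twist equivalent. The theorem follows by noetherian induction.
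\end{proof}

\section{Questions}

\begin{question}
Theorem \ref{koszul} concerns the limit $\Cc_0$. Is every block of every modular category in characteristic zero already Koszul?
\end{question}

\begin{question}
Is the spectrum of the cohomology ring of a modular category always a symplectic singularity? For small quantum groups at roots of unity of large order it is the nilpotent cone \cite{GK}.
\end{question}

\begin{question}
Does Theorem \ref{A} hold in positive characteristic? Our method does not apply there, and Theorem \ref{B} fails already for cyclic groups.
\end{question}

\end{document}
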